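\documentclass[12pt, leqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate, url}
\swapnumbers

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{ques}[defi]{Question}
\newtheorem*{thm*}{Theorem}

\newcommand{\nat}{\mathbb{N}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\mc}{\mathcal}
\newcommand{\ovl}{\overline}
\newcommand{\Li}[1]{\mathbb{L}^{#1}}
\newcommand{\Ti}[1]{\mathbb{T}^{#1}}
\newcommand{\Ai}[1]{\mathbb{A}^{#1}}
\newcommand{\Si}[1]{\mathbb{S}^{#1}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\charac}{char}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Function fields over higher local fields]{The $u$-invariant of function fields over higher local fields}
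\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the $u$-invariant of all function fields, in any number of variables, over all higher local fields, with no restriction on the characteristic or the residue characteristic.
It follows that top-fold Pfister forms over these function fields are linked, which answers a question of Daans for this class of fields.
The proof rests on a lifting theorem for systems of quadratic forms which holds in mixed characteristic and for arbitrary residue fields.
We also prove a conjecture of Parimala and Suresh, in any number of variables, for residue fields which are finitely generated over a higher local field.

\medskip\noindent
{\sc Classification (MSC 2020):} 11E81 (primary), 11D72, 11E08, 12J10 (secondary)
\end{abstract}
\maketitle

\section{Introduction}
A quadratic form over a finite field has a non-trivial zero as soon as it has three variables.
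Over $\qq_p$ or $\ff_p(T)$ one needs five.
In terms of the \emph{$u$-invariant} $u(K)$, the supremum of the dimensions of anisotropic quadratic forms over a field $K$, this reads
$$ u(\ff_p) = 2 \qquad\text{and}\qquad u(\qq_p) = u(\ff_p(T)) = 4. $$
One expects the doubling to continue, both when a field is replaced by a complete discretely valued field having it as residue field, and when a variable is adjoined.

The first operation leads to higher local fields.
We call $K$ a \emph{higher local field of height $d$} if there are fields $K_1, \ldots, K_d = K$ such that $K_1$ is finite and $K_{i+1}$ is a complete discretely valued field with residue field $K_i$ for $i<d$.
(These are often called $(d-1)$-dimensional local fields. Our indexing is that of \cite{Daans}.)
An example of height $3$ is the field $\qq_2\{\!\{t\}\!\}$ of series $\sum_{i \in \zz} a_it^i$ whose coefficients $a_i \in \qq_2$ are bounded and tend to $0$ as $i \to -\infty$. Its residue field is $\ff_2(\!(t)\!)$.

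For a function field $F$ in $m$ variables over such a field $K$, the expected value is $u(F) = 2^{d+m}$.
If $\charac(K) > 0$, this follows from theorems of Chevalley, Lang and Greenberg \cite{Lang, Greenberg}.
In characteristic $0$ the problem is much harder.
Parimala and Suresh \cite{PS10} treated curves over non-dyadic $p$-adic fields, and Harbater, Hartmann and Krashen \cite[Corollary 4.14]{HHK} used patching to cover all cases with $m=1$ and $\charac(K_1) \neq 2$.
Leep \cite{Leep}, building on work of Heath-Brown \cite{HB}, allowed any $m$ when $K$ is a $p$-adic field, and his method extends to iterated Laurent series over such a field.
These results do not reach curves over $\qq_2\{\!\{t\}\!\}$, nor surfaces over $\qq_p\{\!\{t\}\!\}$ for any $p$.

The bound $u(F) \leq 2^n$ implies that $n$-fold Pfister forms over $F$ are linked, i.e.~any two of them share an $(n-1)$-fold Pfister subform.
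Daans \cite[Theorem 6.10]{Daans} established this weaker property for $m=1$ over every higher local field, and pointed out that the known argument for the $u$-invariant is unavailable when $\charac(K_1) = 2$ \cite[Remark 6.4]{Daans}.
We obtain the expected value in all cases.

\begin{thm*}[see Theorem \ref{T:main}]
Let $K$ be a higher local field of height $d$, and let $F/K$ be a finitely generated extension of transcendence degree $m$.
Then $u(F) = 2^{d+m}$.
In particular, $(d+m)$-fold Pfister forms over $F$ are linked.
\end{thm*}

In \cite{Daans}, $K$ is called an \emph{$\Li{d}$-field} if over each function field in one variable over $K$ the $(d+1)$-fold Pfister forms are linked and the $(d+2)$-fold ones are isotropic.
That article ends by asking whether $K(T)$ is an $\Li{d+1}$-field whenever $K$ is an $\Li{d}$-field.
By the Theorem, if $K$ is a higher local field of height $d$, then $K(T_1, \ldots, T_m)$ is an $\Li{d+m}$-field for every $m$.

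Parimala and Suresh conjectured in \cite{PS14} that $u(F) \leq 8[k:k^2]$ for a function field $F$ in one variable over a complete discretely valued field of characteristic $0$ with residue field $k$ of characteristic $2$.
They proved this for perfect $k$.
The next result confirms the conjecture, with equality, for all finitely generated $k$ and all function fields $k$ over higher local fields.

\begin{thm*}[see Theorem \ref{T:PS}]
Let $K$ be a complete discretely valued field whose residue field $k$ is finitely generated of transcendence degree $e$ over a higher local field of height $d$.
Let $F/K$ be finitely generated of transcendence degree $m$.
Then $u(F) = 2^{d+e+m+1}$.
If $\charac(k) = 2$, this number equals $2^{m+2}[k:k^2]$.
\end{thm*}

We do not settle Daans's question for arbitrary fields, nor the conjecture of Parimala and Suresh for arbitrary residue fields.

Like Leep, we deduce statements on function fields from statements on systems of quadratic forms over the base field.
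In equal characteristic, a bound on the number of variables of an anisotropic system lifts from $k$ to $k(\!(t)\!)$ by expanding in powers of $t$.
This argument has no counterpart in mixed characteristic.
Our main tool is a stronger property, which does lift.
Say that a system of quadratic forms has \emph{slope greater than $c$} if, for every $s \geq 1$, no $s$ independent linear combinations of its members vanish on a subspace of codimension at most $cs$.
Call a field an \emph{$\Si{d}$-field} if every system of slope greater than $2^d$ over it has a zero at which the Jacobian matrix has full row rank.

\begin{thm*}[see Theorem \ref{T:transfer}]
Let $K$ be a complete discretely valued field with residue field $k$, of any characteristics.
If $k$ is an $\Si{d}$-field, then $K$ is an $\Si{d+1}$-field.
\end{thm*}

The proof uses minimal integral models of systems of quadratic forms.
This idea goes back to Birch and Lewis \cite{BL} and Schmidt \cite{Schmidt} and underlies \cite{HB}; see \cite{Cubic} for a recent treatment of systems of cubic forms by semistability and minimal models.
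Classically one minimises the value of a non-vanishing invariant of the system, and concludes that the reduction has large slope.
But the reduction may be so singular that the invariant vanishes on it, and then the process cannot be repeated.
The new point is that a lower bound on the slope already guarantees a suitable minimal model, whose reduction retains half of the slope (Theorem \ref{T:reduction}).
We can therefore descend through any number of residue fields, perfect or not.
Over the final, finite, residue field we need a result of Heath-Brown, of which Section \ref{sect:finite} contains a short proof.
Neither patching nor Galois cohomology is used.

\section{Preliminaries on systems of quadratic forms}\label{sect:prelim}
We write $\nat$ for the natural numbers including $0$, and $\nat^+$ for the positive ones.
Let $K$ be a field of any characteristic. All vector spaces are finite-dimensional.
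Our reference for quadratic forms is \cite{EKM}.
In the definition of $u(K)$ we allow singular forms.
This convention does not affect the results, as our lower bounds come from non-singular forms.

A \emph{quadratic map} over $K$ is a map $q : V \to W$ of $K$-vector spaces such that $q(ax) = a^2q(x)$ for $a \in K$ and $x \in V$, and such that its \emph{polar map}
$$ b(x,y) = q(x+y) - q(x) - q(y) $$
is bilinear.
After a choice of bases, this is a system of $\dim W$ quadratic forms in $\dim V$ variables.
For $\lambda$ in the dual space $W^*$ we put $q_\lambda = \lambda \circ q$ and $b_\lambda = \lambda \circ b$.
We call $q$ \emph{isotropic} if it has a zero other than $0$.
A zero $x$ is \emph{regular} if $b(x, \cdot) : V \to W$ is surjective.
When $W \neq 0$, a regular zero is non-zero.

\begin{defi}
Let $d \in \nat$.
We call $K$ a \emph{$\Ti{d}$-field} if every quadratic map $V \to W$ over $K$ with $\dim V > 2^d \dim W$ is isotropic.
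We call $K$ an \emph{$\Ai{d}$-field} if there is a Galois extension $E/K$, all of whose finite subextensions have odd degree, such that $E$ is a $\Ti{d}$-field.
\end{defi}

The second notion is a variant of the property $\mc{A}_d(2)$ from \cite{Leep}.
The next two propositions contain the Tsen--Lang argument and Leep's use of it.

\begin{prop}\label{P:Tsen}
Let $F/K$ be an extension of transcendence degree $m \in \nat$.
If $K$ is a $\Ti{d}$-field, then $F$ is a $\Ti{d+m}$-field.
If $K$ is an $\Ai{d}$-field, then $F$ is an $\Ai{d+m}$-field.
\end{prop}
\begin{proof}
Any quadratic map over $F$ is defined over a finitely generated subextension.
For the first statement we may thus assume that $F/K$ is finite or that $F = K(T)$.
In the first case, view the map as a quadratic map over $K$. This multiplies both dimensions by $[F:K]$.
In the second case, take $r$ forms in $n > 2^{d+1}r$ variables with coefficients in $K[T]$ of degree at most $\delta$.
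A zero in polynomials of degree at most $j$ is a zero of $r(2j+\delta+1)$ quadratic forms in $n(j+1)$ variables over $K$, so a non-trivial one exists for large $j$.

For the second statement, let $E/K$ be as in the definition.
Then $EF$ is a $\Ti{d+m}$-field, and $EF/F$ is Galois with group isomorphic to a closed subgroup of that of $E/K$.
\end{proof}

Following \cite{Daans}, a field is \emph{top-$n$-linked} if its $n$-fold quadratic Pfister forms are linked and its $(n+1)$-fold quadratic Pfister forms are hyperbolic.

\begin{prop}\label{P:A-u}
Let $n \in \nat^+$ and let $F$ be an $\Ai{n}$-field.
Then $u(F) \leq 2^n$, and $F$ is top-$n$-linked.
\end{prop}
\begin{proof}
A quadratic form of dimension greater than $2^n$ becomes isotropic over a finite extension of odd degree.
By Springer's Theorem \cite[Corollary 18.5]{EKM} it is isotropic over $F$.
The second statement follows from the first by \cite[Proposition 3.6]{Daans}.
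\end{proof}

\begin{defi}
Let $q : V \to W$ be a quadratic map with $W \neq 0$.
A \emph{null pair} of $q$ is a pair $(U,S)$ of subspaces $U \subseteq V$ and $0 \neq S \subseteq W^*$ such that $q_\lambda$ vanishes on $U$ for all $\lambda \in S$.
The \emph{slope} of $q$ is
$$ \sigma(q) = \min \left\lbrace \frac{\codim U}{\dim S} \;\middle|\; (U,S) \text{ is a null pair of } q \right\rbrace. $$
We call $K$ an \emph{$\Si{d}$-field} if every such map $q$ over $K$ with $\sigma(q) > 2^d$ has a regular zero.
\end{defi}

Only subspaces defined over $K$ enter this definition, so the slope may decrease under a field extension.
Whenever we write $\sigma(q)$, it is understood that $W \neq 0$.

\begin{lem}\label{L:restrict}
Let $c>0$ and let $q : V \to W$ be an anisotropic quadratic map with $\dim V > c\dim W$.
Then $q$ restricts to a quadratic map $q_1 : V_1 \to W_1$ between subspaces of $V$ and $W$ with $W_1 \neq 0$ and $\sigma(q_1) > c$.
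In particular, every $\Si{d}$-field is a $\Ti{d}$-field.
\end{lem}
\begin{proof}
Among the pairs of subspaces with $q(V_1) \subseteq W_1$ and $\dim V_1 > c \dim W_1$, choose one with $\dim W_1$ minimal.
As $q$ is anisotropic, $W_1 \neq 0$.
Let $(U,S)$ be a null pair of $q_1$.
Then $q(U)$ lies in a subspace of dimension $\dim W_1 - \dim S$, so $\dim U \leq c(\dim W_1 - \dim S)$ by minimality.
Hence $\dim V_1 - \dim U > c \dim S$.
For the last statement, note that a regular zero of $q_1$ would be a non-trivial zero of $q$.
\end{proof}

\section{Regular zeros over finite fields}\label{sect:finite}
We show that over a large finite field, slope greater than $2$ forces a regular zero.
In substance this is due to Heath-Brown \cite{HB}, who obtains a better bound on the size of the field.
We follow his strategy of counting all zeros and the singular zeros by exponential sums, but use tangent spaces to count the degenerate forms in the system.

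In this section, $\ff$ is a finite field with $Q$ elements and $q : V \to W$ is a quadratic map over $\ff$, with $n = \dim V$ and $r = \dim W \geq 1$.
We put
$$ C = C(n,r) = 2^n(2n+1)^r. $$
For $\lambda \in W^*$ we consider the subspaces
\begin{align*}
R_\lambda &= \lbrace x \in V \mid b_\lambda(x,V) = 0 \rbrace, \\
A_\lambda &= \lbrace \nu \in W^* \mid b_\nu(R_\lambda, R_\lambda) = 0 \rbrace, \\
S_\lambda &= \lbrace \nu \in W^* \mid q_\nu(R_\lambda) = 0 \rbrace.
\end{align*}
One always has $\lambda \in A_\lambda$.
The spaces $A_\lambda$ and $S_\lambda$ can differ only in characteristic $2$.

\begin{lem}\label{L:count-forms}
Let $a \in \nat$.
There are at most $CQ^a$ elements $\lambda \in W^*$ with $\dim A_\lambda = a$, and at most $CQ^a$ elements $\lambda \in W^*$ with $\lambda \in S_\lambda$ and $\dim S_\lambda = a$.
\end{lem}
\begin{proof}
Fix a basis of $V$.
Each $R_\lambda$ has a complement spanned by a subset of this basis.
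It therefore suffices to fix a decomposition $V = V_1 \oplus V_2$ and to prove the bound $(2n+1)^rQ^a$ for those $\lambda$ with $V = V_1 \oplus R_\lambda$.

Let $\mu$ vary in the affine space associated with $W^*$, and let $\Delta(\mu)$ be the determinant of $b_\mu$ on $V_1$ in a fixed basis.
Where $\Delta(\mu)$ is invertible, there is a unique linear map $p_\mu : V_2 \to V$ with $p_\mu(y) - y \in V_1$ and $b_\mu(p_\mu(y), V_1) = 0$ for all $y$.
By Cramer's rule, the entries of $\Delta(\mu)p_\mu$ are polynomials in $\mu$ of degree at most $n$.
So the coefficients of the quadratic form $g_\mu = q_\mu \circ (\Delta(\mu)p_\mu)$ on $V_2$ are polynomials in $\mu$ of degree at most $2n+1$.
Let $Y$ be the affine scheme defined by these coefficients, and $Y'$ the one defined by the coefficients of the polar form of $g_\mu$.

Now let $V = V_1 \oplus R_\lambda$.
Then $\Delta(\lambda) \neq 0$ and $p_\lambda(V_2) = R_\lambda$.
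Take $\mu = \lambda + \varepsilon\nu$ with $\varepsilon^2 = 0$ and write $p_\mu = p_\lambda + \varepsilon p'$.
Since $b_\lambda(p_\lambda(y), p'(y)) = 0$, we get
$$ q_\mu \circ p_\mu = q_\lambda \circ p_\lambda + \varepsilon\, (q_\nu \circ p_\lambda). $$
Thus $\lambda$ lies on $Y'$, and the tangent space of $Y'$ at $\lambda$ is $A_\lambda$.
Likewise, if $\lambda \in S_\lambda$, then $\lambda$ lies on $Y$, with tangent space $S_\lambda$.

The points to be counted therefore lie on geometric irreducible components of $Y'$, respectively $Y$, of dimension at most $a$.
By B\'ezout's inequality, the degrees of the reduced components of either scheme add up to at most $(2n+1)^r$.
An affine variety of dimension $j$ and degree $\delta$ contains at most $\delta Q^j$ points with coordinates in $\ff$, and the bound follows.
\end{proof}

\begin{lem}\label{L:count-zeros}
Let $\gamma$ be a real number with $\dim S - \frac{1}{2}\codim U \leq \gamma$ for all null pairs $(U,S)$ of $q$.
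Then the number $Z$ of zeros of $q$ in $V$ satisfies
$$ \lvert Z - Q^{n-r} \rvert \leq rC\,Q^{n-r+\gamma}. $$
\end{lem}
\begin{proof}
Let $\psi$ be a non-trivial additive character of $\ff$ and put $G_\lambda = \sum_{x \in V} \psi(q_\lambda(x))$.
Then $Z = Q^{-r}\sum_{\lambda \in W^*} G_\lambda$ and $G_0 = Q^n$. Moreover,
$$ \lvert G_\lambda \rvert^2 = \sum_{x,y \in V} \psi\bigl(q_\lambda(y) + b_\lambda(x,y)\bigr) = Q^n \sum_{y \in R_\lambda} \psi(q_\lambda(y)). $$
The restriction of $q_\lambda$ to $R_\lambda$ is additive.
If it is non-zero, then $\charac(\ff) = 2$ and it maps onto $\ff$, whence $G_\lambda = 0$.
Otherwise $\lambda \in S_\lambda$.
In that case, if $\lambda \neq 0$, then $(R_\lambda, S_\lambda)$ is a null pair, and
$$ \lvert G_\lambda \rvert = Q^{n - \frac{1}{2}\codim R_\lambda} \leq Q^{n + \gamma - \dim S_\lambda}. $$
We group these $\lambda$ according to $\dim S_\lambda \in \lbrace 1, \ldots, r \rbrace$ and apply Lemma \ref{L:count-forms}.
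\end{proof}

\begin{thm}[Heath-Brown]\label{T:finite}
If $\sigma(q) > 2$ and $Q \geq 16r^2C^2$, then $q$ has a regular zero.
\end{thm}
\begin{proof}
Every null pair $(U,S)$ of $q$ satisfies
\begin{equation}\label{eq:slope}
\codim U \geq 2\dim S + 1.
\end{equation}
Lemma \ref{L:count-zeros} with $\gamma = -\frac{1}{2}$ shows that $q$ has at least $\frac{3}{4}Q^{n-r}$ zeros.

A zero which is not regular lies in $R_\lambda$ for some $\lambda \neq 0$, and hence in
$$ U_\lambda = \lbrace y \in R_\lambda \mid q_\nu(y) = 0 \text{ for all } \nu \in A_\lambda \rbrace. $$
This set is a subspace, because $q_\nu$ is additive on $R_\lambda$ for $\nu \in A_\lambda$.
Fix $\lambda \neq 0$ and put $a = \dim A_\lambda \geq 1$ and $h = \codim U_\lambda$.
As $(U_\lambda, A_\lambda)$ is a null pair, $h \geq 2a+1$.
A null pair $(U,S)$ of the restriction $U_\lambda \to W$ of $q$ is also a null pair of $q$, so \eqref{eq:slope} gives
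$$ \dim S - \tfrac{1}{2}\dim(U_\lambda/U) \leq \tfrac{1}{2}(h-1). $$
We apply Lemma \ref{L:count-zeros} to this restriction, noting that $C(n-h,r) \leq C$.
The number of zeros of $q$ in $U_\lambda$ is thus at most
$$ Q^{n-h-r}\bigl(1 + rCQ^{(h-1)/2}\bigr) \leq 2rC\,Q^{n-r-(h+1)/2} \leq 2rC\,Q^{n-r-a-1}. $$
Summing over $\lambda$ by means of Lemma \ref{L:count-forms}, we find that at most $2r^2C^2Q^{n-r-1} \leq \frac{1}{8}Q^{n-r}$ zeros fail to be regular.
\end{proof}

\begin{cor}\label{C:finite}
An infinite algebraic extension of a finite field is an $\Si{1}$-field.
\end{cor}
\begin{proof}
A quadratic map over such a field is defined over arbitrarily large finite subfields, and its slope over a subfield is at least its slope over the whole field.
\end{proof}

\section{Valued fields and reduction of quadratic maps}\label{sect:valued}
In this section $(K,v)$ is a henselian valued field with value group $\zz$, valuation ring $\mc{O}$, uniformiser $\pi$ and residue field $k$.
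Nothing is assumed about $k$.
We do assume that $(K,v)$ is \emph{excellent}, by which we mean that its completion is a separable extension of $K$.
This is automatic if $K$ is complete or of characteristic $0$.

\begin{thm}[Greenberg]\label{T:Greenberg}
If a finite system of polynomial equations over $\mc{O}$ has a solution modulo $\pi^N$ for every $N \in \nat$, then it has a solution in $\mc{O}$.
\end{thm}
\begin{proof}
See \cite[Theorem 1]{Greenberg}.
\end{proof}

Let $q : V \to W$ be a quadratic map over $K$.
A \emph{model} of $q$ is a pair $(L,M)$ of $\mc{O}$-lattices of full rank, $L \subseteq V$ and $M \subseteq W$, with $q(L) \subseteq M$.
Models exist, since $M$ can be taken as large as we like.
A model satisfies $b(L,L) \subseteq M$, so $q$ induces a quadratic map
$$ \ovl{q} : L/\pi L \to M/\pi M $$
over $k$, the \emph{reduction} of the model.
We write $\ell$ for the length of an $\mc{O}$-module.

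The following lemma replaces the invariant used in the classical minimisation procedure.

\begin{lem}\label{L:bounded}
Let $(L_0,M_0)$ be a model of $q$ and let $0 < \eta < \frac{1}{2}\sigma(q)$.
Then $\ell(M_0/M)$ is bounded as $(L,M)$ ranges over the models with
$$ L \subseteq L_0, \qquad M \subseteq M_0 \qquad\text{and}\qquad \ell(L_0/L) \leq \eta\,\ell(M_0/M). $$
\end{lem}
\begin{proof}
Put $n = \dim V$ and $r = \dim W$.
Suppose that $(L_s,M_s)_{s \geq 1}$ is a sequence of such models for which the numbers $m_s = \ell(M_0/M_s)$ are positive and tend to infinity.
By the elementary divisor theorem there are bases $(e_{s,i})_{i \leq n}$ of $L_0$ and $(f_{s,j})_{j \leq r}$ of $M_0$, and natural numbers $a_{s,i}$ and $c_{s,j}$, such that
$$ L_s = \bigoplus_{i=1}^n \pi^{a_{s,i}}\mc{O}e_{s,i} \qquad\text{and}\qquad M_s = \bigoplus_{j=1}^r \pi^{c_{s,j}}\mc{O}f_{s,j}. $$
We have $\sum_i a_{s,i} \leq \eta m_s$ and $\sum_j c_{s,j} = m_s$.
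After passing to a subsequence, the limits $\alpha_i = \lim_s a_{s,i}/m_s$ and $\gamma_j = \lim_s c_{s,j}/m_s$ exist.
They are non-negative and satisfy
\begin{equation}\label{eq:weights}
\sum_{i=1}^n \alpha_i \leq \eta \qquad\text{and}\qquad \sum_{j=1}^r \gamma_j = 1.
\end{equation}

For a real number $\tau > 0$, let $I_\tau = \lbrace i \mid 2\alpha_i < \tau \rbrace$ and $J_\tau = \lbrace j \mid \gamma_j > \tau \rbrace$.
We claim that
\begin{equation}\label{eq:levels}
n - \lvert I_\tau \rvert \geq \sigma(q)\lvert J_\tau \rvert.
\end{equation}
We may assume that $J_\tau \neq \emptyset$.
Consider the following condition on bases $(e_i)$ of $L_0$ and $(f_j)$ of $M_0$:
\begin{quote}
for all $i,i' \in I_\tau$ and $j \in J_\tau$, the $f_j$-coordinates of $q(e_i)$ and of $b(e_i,e_{i'})$ are zero.
\end{quote}
This is a finite system of polynomial equations over $\mc{O}$.
Its unknowns are the entries of the two base change matrices, relative to fixed bases of $L_0$ and $M_0$, together with the inverses of their determinants.

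Since $q(L_s) \subseteq M_s$, the $f_{s,j}$-coordinate of $q(e_{s,i})$ has value at least $c_{s,j} - 2a_{s,i}$, and that of $b(e_{s,i},e_{s,i'})$ has value at least $c_{s,j} - a_{s,i} - a_{s,i'}$.
For $i,i' \in I_\tau$ and $j \in J_\tau$ these numbers tend to infinity with $s$, because $\gamma_j > \tau > \alpha_i + \alpha_{i'}$.
So our system has a solution modulo every power of $\pi$.
By Theorem \ref{T:Greenberg} there are bases $(e_i)$ and $(f_j)$ which satisfy the condition exactly.
Let $U$ be the $K$-span of the $e_i$ with $i \in I_\tau$, and let $S$ be the $K$-span of the dual basis vectors $f_j^*$ with $j \in J_\tau$.
Then $(U,S)$ is a null pair of $q$, which proves \eqref{eq:levels}.

Integrating \eqref{eq:levels} over $\tau \in (0,\infty)$ yields $\sum_i 2\alpha_i \geq \sigma(q)\sum_j \gamma_j$.
By \eqref{eq:weights} we get $2\eta \geq \sigma(q)$, contrary to the choice of $\eta$.
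\end{proof}

\begin{thm}\label{T:reduction}
Every quadratic map $q : V \to W$ over $K$ with $W \neq 0$ has a model whose reduction satisfies $\sigma(\ovl{q}) \geq \frac{1}{2}\sigma(q)$.
\end{thm}
\begin{proof}
We may assume that $\sigma(q) > 0$.
The slope of a reduction is a fraction with numerator at most $\dim V$ and denominator at most $\dim W$, so it has only finitely many possible values.
It is therefore enough to find, for each $\eta$ with $0 < \eta < \frac{1}{2}\sigma(q)$, a model with $\sigma(\ovl{q}) \geq \eta$.

Fix a model $(L_0,M_0)$.
For models $(L,M)$ with $L \subseteq L_0$ and $M \subseteq M_0$, put
$$ \Phi(L,M) = \ell(L_0/L) - \eta\,\ell(M_0/M). $$
Then $\Phi(L_0,M_0) = 0$, and by Lemma \ref{L:bounded} the function $\Phi$ takes only finitely many non-positive values.
Hence it attains its minimum at some model $(L,M)$.

Let $(U,S)$ be a null pair of the reduction of $(L,M)$.
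Let $L' \subseteq L$ be the preimage of $U$, and let $M' \subseteq M$ be the preimage of the common kernel of the elements of $S$.
Then $q(L') \subseteq M'$, so $(L',M')$ is a model, and
$$ 0 \leq \Phi(L',M') - \Phi(L,M) = \codim U - \eta\dim S. $$
This shows that $\sigma(\ovl{q}) \geq \eta$.
\end{proof}

The factor $\frac{1}{2}$ cannot be improved: the form $X^2 - \pi Y^2$ has slope $2$, and each of its reductions has slope at most $1$.

\begin{lem}\label{L:Hensel}
If the reduction of a model $(L,M)$ of $q$ has a regular zero, then so does $q$.
\end{lem}
\begin{proof}
By Hensel's Lemma for systems of equations, the regular zero lifts to a zero $x \in L$ of $q$.
The map $b(x,\cdot) : L \to M$ is surjective modulo $\pi$, hence surjective.
\end{proof}

\begin{thm}\label{T:transfer}
Let $d \in \nat$.
If $k$ is an $\Si{d}$-field, then $K$ is an $\Si{d+1}$-field.
\end{thm}
\begin{proof}
Let $\sigma(q) > 2^{d+1}$.
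By Theorem \ref{T:reduction}, some reduction of $q$ has slope greater than $2^d$, and hence has a regular zero.
Now apply Lemma \ref{L:Hensel}.
\end{proof}

We end the section with two standard facts.
An algebraic extension of a henselian valued field is called \emph{inert} if each finite subextension has a separable residue field extension of the same degree.

\begin{lem}\label{L:inert}
An inert extension $E$ of a complete discretely valued field $K_0$ is henselian, discretely valued and excellent.
\end{lem}
\begin{proof}
Only excellence in positive characteristic needs an argument.
Let $\widehat{E}$ be the completion of $E$.
As $E/K_0$ is separable and algebraic, the perfect hull of $E$ is the tensor product over $K_0$ of $E$ with the perfect hull of $K_0$.
So it suffices to show that $\widehat{E}$ is linearly disjoint from every finite purely inseparable extension $K'/K_0$.

Since $K_0$ is complete, $[K':K_0] = ef$, where $e$ is the ramification index and $f$ the residue degree.
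The field $\widehat{E}$ has the same value group as $K_0$.
Its residue field is separable over that of $K_0$, whereas the residue field of $K'$ is purely inseparable over it.
Hence $\widehat{E}K'/\widehat{E}$ has ramification index at least $e$ and residue degree at least $f$, and so has degree $[K':K_0]$.
\end{proof}

\begin{lem}\label{L:dense}
If $K$ has a dense subfield which is a $\Ti{d}$-field, then $K$ is a $\Ti{d}$-field.
\end{lem}
\begin{proof}
Take $r$ quadratic forms over $\mc{O}$ in more than $2^dr$ variables.
For each $N$, they are congruent modulo $\pi^N$ to forms over the dense subfield.
The latter have a common zero with coordinates in $\mc{O}$, one of which equals $1$.
The same coordinate occurs for infinitely many $N$.
We set it equal to $1$ and apply Theorem \ref{T:Greenberg}.
\end{proof}

\section{Function fields over higher local fields}\label{sect:main}
We begin with systems of quadratic forms over the higher local fields themselves.

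\begin{thm}\label{T:systems}
Let $K$ be a higher local field of height $d$, with finite residue field $K_1$ at the bottom.
\begin{enumerate}[(i)]
\item There is a Galois extension $E/K$ with group $\zz_3$, inert if $d \geq 2$, such that $E$ is an $\Si{d}$-field. In particular, $K$ is an $\Ai{d}$-field.
\item Let $r \in \nat^+$ and assume that $\lvert K_1 \rvert \geq 16r^2\,C(2^dr+1,r)^2$. Then any $r$ quadratic forms over $K$ in more than $2^dr$ variables have a non-trivial common zero over $K$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $K_1, \ldots, K_d = K$ be the defining sequence of fields.

(i) Let $E_1$ be the union of the extensions of $K_1$ of degree a power of $3$.
This is a Galois extension with group $\zz_3$, and it is an $\Si{1}$-field by Corollary \ref{C:finite}.
Given $E_i$, let $E_{i+1}$ be the inert extension of $K_{i+1}$ with residue field $E_i$.
It is again Galois with group $\zz_3$.
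By Lemma \ref{L:inert}, Theorem \ref{T:transfer} applies to $E_{i+1}$.
By induction, $E = E_d$ is an $\Si{d}$-field, and hence a $\Ti{d}$-field by Lemma \ref{L:restrict}.

(ii) We may assume that there are exactly $2^dr+1$ variables.
Suppose that the system is anisotropic.
By Lemma \ref{L:restrict} it has a restriction $q_d$ of slope greater than $2^d$.
Repeated use of Theorem \ref{T:reduction} gives quadratic maps $q_i$ over $K_i$ with $\sigma(q_i) > 2^i$, where $q_i$ is a reduction of $q_{i+1}$.
As $C$ is increasing in both arguments, $q_1$ has a regular zero by Theorem \ref{T:finite}.
By Lemma \ref{L:Hensel} so does $q_d$, a contradiction.
\end{proof}

Lower bounds come from the usual residue argument.
Let us say that a field $F$ has a \emph{residue chain of length $n$} if there are fields $k_1, \ldots, k_n = F$ such that $k_1$ is finite and $k_i$ is the residue field of a discrete valuation on $k_{i+1}$ for $i<n$.

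\begin{lem}\label{L:lower}
Suppose that $K$ has a residue chain of length $n$, and let $F/K$ be finitely generated of transcendence degree $m$.
Then $F$ has a residue chain of length $n+m$, and there is an anisotropic non-singular quadratic form of dimension $2^{n+m}$ over $F$.
\end{lem}
\begin{proof}
The $T$-adic valuation gives $K(T)$ a residue chain of length $n+1$.
A discrete valuation extends to any finite field extension as a discrete valuation with finite residue field extension.
So a finite extension of a field has a residue chain of the same length, and the first statement follows.

Over a finite field, the norm form of the quadratic extension is anisotropic and non-singular.
Suppose that $\varphi$ is a quadratic form over a discrete valuation ring with uniformiser $\pi$, and that its reduction is anisotropic and non-singular.
Then $\varphi$ takes an even value at every non-zero vector, so $\varphi \perp \pi\varphi$ is anisotropic and non-singular over the fraction field.
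The second statement follows by induction along the chain.
\end{proof}

\begin{thm}\label{T:main}
Let $K$ be a higher local field of height $d$, and let $F/K$ be finitely generated of transcendence degree $m$.
Then $u(F) = 2^{d+m}$, and $F$ is top-$(d+m)$-linked.
\end{thm}
\begin{proof}
By Theorem \ref{T:systems} and Proposition \ref{P:Tsen}, $F$ is an $\Ai{d+m}$-field.
Proposition \ref{P:A-u} gives the linkage and the upper bound, and Lemma \ref{L:lower} gives the lower bound.
\end{proof}

\begin{cor}
In the situation of Theorem \ref{T:main}, $F$ is an $\Li{d+m}$-field.
\end{cor}
\begin{proof}
Apply the theorem to the function fields in one variable over $F$.
\end{proof}

For instance, $\qq_2\{\!\{t\}\!\}(X)$ has $u$-invariant $16$.
For every prime $p$, the field $\qq_p\{\!\{t\}\!\}(X,Y)$ has $u$-invariant $32$, and its $5$-fold Pfister forms are linked.

We can also let the residue field be a function field.

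\begin{thm}\label{T:PS}
Let $K$ be a complete discretely valued field whose residue field $k$ is finitely generated of transcendence degree $e$ over a higher local field $k_0$ of height $d$.
Let $F/K$ be finitely generated of transcendence degree $m$, and put $n = d+e+m+1$.
Then $u(F) = 2^n$, and $F$ is top-$n$-linked.
If $\charac(k) = 2$, then $u(F) = 2^{m+2}[k:k^2]$.
\end{thm}
\begin{proof}
By Cohen's structure theory \cite[Sections 28 and 29]{Matsumura}, $K$ has a subfield $K'$ which is complete and discretely valued for the induced valuation and has residue field $k_0$.
Indeed, in equal characteristic we may write $K = k(\!(\pi)\!)$ and take $K' = k_0(\!(\pi)\!)$.
In mixed characteristic, the inclusion $k_0 \subseteq k$ lifts to an embedding of a Cohen ring of $k_0$ into the valuation ring of $K$, and we take its fraction field.
The field $K'$ is a higher local field of height $d+1$.
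Let $E'/K'$ be the inert extension from Theorem \ref{T:systems}. It is a $\Ti{d+1}$-field.

Lift a transcendence basis of $k/k_0$ to elements $x_1, \ldots, x_e \in K$, and let $K''$ be the closure of $K'(x_1, \ldots, x_e)$ in $K$.
The extension $K/K''$ of complete fields has finite ramification index and finite residue degree, so it is finite.
The compositum $E'' = E'K''$ is inert over $K''$, so it is henselian, discretely valued and excellent by Lemma \ref{L:inert}.
Its subfield $E'(x_1, \ldots, x_e)$ is dense, and is a $\Ti{d+e+1}$-field by Proposition \ref{P:Tsen}.
By Lemma \ref{L:dense}, $E''$ is a $\Ti{d+e+1}$-field, and so is its finite extension $E'K$.
Since $E'K/K$ is Galois with group a closed subgroup of $\zz_3$, we conclude that $K$ is an $\Ai{d+e+1}$-field.

Propositions \ref{P:Tsen} and \ref{P:A-u} now show that $u(F) \leq 2^n$ and that $F$ is top-$n$-linked.
By Lemma \ref{L:lower}, $k$ has a residue chain of length $d+e$. So $K$ has one of length $d+e+1$, and the same lemma gives $u(F) \geq 2^n$.
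Finally, if $\charac(k) = 2$, then $k_0$ is a field of iterated Laurent series in $d-1$ variables over a finite field, whence $[k:k^2] = 2^{d-1+e}$.
\end{proof}

Thus the property $\Ti{d}$ behaves well under transcendental extensions, while the stronger property $\Si{d}$ behaves well under discrete valuations.
To compute the $u$-invariant when the two operations alternate in an arbitrary order, one would like a single property that is compatible with both.

\begin{ques}
Let $d \in \nat^+$.
Does the property $\Si{d}$ for a field $K$ imply the property $\Si{d+1}$ for all extensions of $K$ of transcendence degree one?
\end{ques}

\end{document}
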